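\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Dec}{\operatorname{DHolant}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\F}{\mathcal F}
\newcommand{\blank}{\sqcup}

\title{\bf Beyond CSP: Boolean Holant Decision Problems Capture NP,\\
and a Dichotomy for Eulerian Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dichotomy for Boolean Holant problems has no counterpart for their decision versions, unless $\mathrm P=\mathrm{NP}$. For every language $L$ in NP there is a single Boolean relation with arrow reversal symmetry ({\sc ars}) whose Holant decision problem is polynomial-time equivalent to $L$. Thus Boolean constraint satisfaction with two occurrences of each variable realizes every complexity in NP, and if $\mathrm P\ne\mathrm{NP}$ no algorithm recognizes its tractable cases. The proof uses sparse perturbations of a parity constraint that test how they have been wired together. In contrast, we prove that every Eulerian orientation decision problem, with or without {\sc ars}, is either in P or NP-complete.
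\end{abstract}

\noindent{\bf Keywords:} Holant problem, edge CSP, Eulerian orientation, NP-intermediate problem.

\section{Introduction}

One of the first facts of graph theory is that the number of vertices of odd degree is even. It has an exact converse. In a connected graph, every prescription of degree parities with an even sum is met by some subgraph. When the sum is odd there is no such subgraph, but the failure belongs to no particular place: one can satisfy all vertices but one, and choose that one freely. This is the principle behind Tseitin's formulas~\cite{Tseitin}. A single exception to the parity rule, anywhere in the graph, removes the obstruction. What can be expressed by constraints that make such exceptions on a very small fraction of their inputs?

We show that they express every problem in NP. This answers, in the negative, the question whether Boolean Holant decision problems admit a complexity dichotomy.

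The problems are defined as follows. Fix a finite set $\F$ of Boolean relations. The input is a graph with a relation from $\F$ at each vertex, applied to the incident half-edges. In $\Dec(=_2\mid\F)$ the two halves of every edge must take equal values, and we ask whether all relations can be satisfied. This is the constraint satisfaction problem (CSP) in which every variable occurs twice, also called edge CSP. In $\Dec(\neq_2\mid\F)$ the two halves must take opposite values, so we ask for an orientation that obeys the local rules. In both cases the question is whether a Holant partition function with $0$-$1$ signatures is nonzero. No auxiliary relations, such as constants, are assumed.

For computing the partition function, the classification program has succeeded. Cai, Fu and Shao~\cite{CFS} proved a dichotomy for weighted Eulerian orientations with \emph{arrow reversal symmetry} ({\sc ars}), which for a relation means closure under complementing all bits. Their theorem led to the dichotomy for real Boolean Holant problems~\cite{SC}. Dichotomies followed for all weighted Eulerian orientation problems~\cite{MWX,GSS}, for complex Boolean Holant problems~\cite{LMW}, and most recently for every finite domain~\cite{Zhou}. For deciding satisfiability, ordinary CSP has Schaefer's dichotomy on the Boolean domain~\cite{Schaefer}, and that of Bulatov and Zhuk on every finite domain~\cite{Bulatov,Zhuk}. One might expect Holant decision problems to have a dichotomy as well. This fails already on the Boolean domain.

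\begin{theorem}\label{intro-main}
For every language $L\in\mathrm{NP}$ there is a Boolean relation $R$ with {\sc ars} such that $L$, $\Dec(=_2\mid R)$ and $\Dec(\neq_2\mid R)$ are equivalent under polynomial-time Turing reductions.
\end{theorem}

For example, one of these problems is equivalent to integer factoring, and another to graph isomorphism.

\begin{corollary}\label{intro-cor}
Suppose $\mathrm P\neq\mathrm{NP}$. Then some Boolean Holant decision problem is neither in {\rm P} nor {\rm NP}-complete. Moreover, given the truth table of $R$, it is undecidable whether $\Dec(=_2\mid R)$ is in {\rm P}, and undecidable whether it is {\rm NP}-complete. The same holds with $\neq_2$.
\end{corollary}

The search for a version of Schaefer's theorem with two occurrences per variable goes back to Istrate~\cite{Istrate}. When both constants are available, Feder~\cite{Feder} showed that Schaefer's classification applies unless all relations are delta-matroids. Later work concentrated on algorithms for delta-matroids; see~\cite{DF,KKR}. Theorem~\ref{intro-main} shows that the availability of constants is an essential hypothesis in that program.

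The closest precedent for our theorem is due to Feder and Vardi~\cite{FV}. They showed that several logical extensions of CSP, including one with inequality between variables, contain an equivalent of every NP problem. We take from them the plan of running an oblivious machine on a grid and making malformed grids easy. Their logics can state that two variables are distinct. A Boolean relation sees only bits, and the input may connect its half-edges in any way at all. Our main work is to make the relations detect every harmful wiring, without creating a gadget that could be used to prove NP-hardness.

The construction depends on conservation modulo $2$. Conservation over the integers has the opposite effect. An \emph{Eulerian orientation} (EO) relation is one in which every tuple has equally many $0$'s and $1$'s.

\begin{theorem}\label{intro-eo}
For every finite set $\F$ of {\rm EO} relations, $\Dec(\neq_2\mid\F)$ is either in {\rm P} or {\rm NP}-complete.
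\end{theorem}

Section~\ref{prelim} gives preliminaries. Section~\ref{outline} states both results precisely and outlines the proofs. Sections~\ref{tiles}--\ref{wiring} prove Theorem~\ref{intro-main}, and Section~\ref{eo} proves Theorem~\ref{intro-eo}.

\section{Preliminaries}\label{prelim}

\subsection{Definitions and notations}

The members of $\F$ are nonempty relations of positive arity. We write $\bar\alpha$ for the complement of a bit string $\alpha$. Its \emph{weight} is its number of $1$'s, and its \emph{parity} is its weight modulo $2$. Sums of bits are taken modulo $2$.

Graphs may have loops and parallel edges. A \emph{signed graph} has a sign $\epsilon_e\in\{0,1\}$ on each edge $e$. An \emph{assignment} gives a bit to each half-edge so that the two bits of $e$ sum to $\epsilon_e$. To \emph{flip} an edge is to complement both of its bits. The parity of a vertex is the sum of the bits on its half-edges.

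A \emph{signed instance} over $\F$ is a signed graph in which each vertex has an ordering of its half-edges and a relation of $\F$ of the corresponding arity. A \emph{solution} is an assignment that satisfies all these relations. The instances of $\Dec(=_2\mid\F)$ have all signs $0$, and those of $\Dec(\neq_2\mid\F)$ have all signs $1$.

A \emph{cut} is the set $\delta(S)$ of edges with exactly one end in a vertex set $S$. The symmetric difference of two cuts is a cut. If all degrees are even, every cut has even size. We use the following standard facts throughout.

\begin{lemma}\label{parity}
Prescribe a parity $b_v$ for every vertex of a signed graph. An assignment with these parities exists if and only if $\sum b_v=\sum\epsilon_e$ in every component. Suppose one exists, and let $T$ be a maximal spanning forest. Then the edges outside $T$ can be set arbitrarily, and they determine the edges of $T$. Changing one of them flips its fundamental cycle. In particular, an edge has the same value in all these assignments if and only if it is a bridge.
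\end{lemma}

\subsection{Gadget construction}

Gadgets are needed only for $\Dec(\neq_2\mid\F)$. To \emph{merge} two variables of a relation, require them to be different and project them out. A relation is \emph{realizable} from $\F$ if it is obtained by Cartesian products, merging and permutation of variables. A realizable relation may be used in an instance, by substituting its gadget. Everything realizable from EO relations is an EO relation.

Let $\neq_{2k}$ be the relation $\{0^k1^k,1^k0^k\}$. Merging a variable of $\neq_{2k}$ with a variable of $\neq_4$ gives $\neq_{2k+2}$, and merging two opposite variables of $\neq_4$ gives $\neq_2$. So $\neq_4$ realizes every $\neq_{2k}$ by a gadget of linear size, as in~\cite{CFS}.

\subsection{Tractable relations and NP-hardness results}

Let $\maj$ and $\oplus$ denote majority and sum modulo $2$ of three bits. They act on three tuples coordinatewise, and both commute with complementation. We use the following case of Schaefer's theorem.

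\begin{theorem}[\cite{Schaefer}]\label{schaefer}
Let $\mathcal G$ be a finite set of Boolean relations containing $\neq_2$. If all its relations are closed under $\maj$, or all are closed under $\oplus$, then $\mathrm{CSP}(\mathcal G)$ is in {\rm P}. Otherwise it is {\rm NP}-complete.
\end{theorem}

Identify a tuple with its set of $1$'s. A nonempty relation $R$ of constant weight is a \emph{matroid} if for all $A,A'\in R$ and $i\in A\setminus A'$ there is $j\in A'\setminus A$ with $A-i+j\in R$. Its tuples are called bases. Whether two matroids with polynomial-time independence tests have a common basis can be decided in polynomial time~\cite{Edmonds}.

\section{Main Results and Proof Outline}\label{outline}

\begin{theorem}\label{main}
From a polynomially clocked nondeterministic machine for $L\subseteq\{0,1\}^*$ one can compute a set $\F_L$ of six Boolean relations with {\sc ars} such that:
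\begin{enumerate}
\item $L$ has polynomial-time many-one reductions to $\Dec(=_2\mid\F_L)$ and to $\Dec(\neq_2\mid\F_L)$.
\item Satisfiability of signed instances over $\F_L$ is decidable in polynomial time with an oracle for $L$.
\end{enumerate}
\end{theorem}

For $\varphi\in\{\maj,\oplus\}$, call a set $\F$ of EO relations \emph{$\varphi$-up} if, for all $R\in\F$ and $\alpha,\beta,\gamma\in R$, the tuple $\varphi(\alpha,\beta,\gamma)$ either belongs to $R$ or has more $1$'s than $0$'s. Define \emph{$\varphi$-down} in the same way with fewer $1$'s than $0$'s. For $\oplus$ these conditions come from the counting classification~\cite{MWX,GSS}.

\begin{theorem}\label{main-eo}
Let $\F$ be a finite set of {\rm EO} relations. Then $\Dec(\neq_2\mid\F)$ is {\rm NP}-complete unless one of the following holds, in which case it is in {\rm P}.
\begin{enumerate}
\item Every instance is satisfiable.
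\item Every relation of $\F$ is a matroid.
\item $\F$ is $\varphi$-up or $\varphi$-down for some $\varphi\in\{\maj,\oplus\}$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{main} has four steps.
\begin{enumerate}
\item We express $L$ as a tiling problem on labeled tori (Lemma~\ref{tiling}).
\item We divide the variables of each relation into four large \emph{ports}. The relation is a parity constraint, except when a port shows one of a few special patterns, called \emph{signals}. Some signals carry tile colors. The others test the wiring.
\item Using an Eulerian orientation, we show that signals can be avoided almost everywhere (Lemma~\ref{silence}). So parity is the only possible obstruction, and one successful exception removes it. We also eliminate cuts of size two (Lemma~\ref{split}).
\item In the remaining instances an exception can arise in three ways: a signal is sent and not received, a square of the grid fails to close, or the whole instance is a tiled board (Lemma~\ref{criterion}). The first two can be tested in polynomial time. When both are absent, the third reduces to $L$.
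\end{enumerate}

For Theorem~\ref{main-eo}, we show that $\neq_4$ is realizable when conditions 1 and 2 fail. With $\neq_4$, the failure of condition 3 gives a reduction from an NP-complete CSP.

\section{From NP to Tilings of Tori}\label{tiles}

We use six \emph{labels}: corner, wall, interior, and three floor labels $0,1,\blank$. A \emph{tile} has a horizontal color on each of its east and west sides, and a vertical color on each of its north and south sides. Each label $\ell$ will have a finite set $\mathcal T_\ell$ of tiles.

A \emph{board} is a finite labeled set with two permutations $h$ and $k$. A \emph{tiling} gives each element $v$ a tile allowed by its label. The east color of $v$ must equal the west color of $h(v)$, and the north color of $v$ must equal the south color of $k(v)$. A board is a \emph{torus} if $h$ and $k$ commute and together act transitively.

\begin{lemma}\label{tiling}
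For every $L\in\mathrm{NP}$ there are tile sets with the following properties.
\begin{enumerate}
\item From a word $w$ one can compute in polynomial time a torus with exactly one corner that has a tiling if and only if $w\in L$.
\item Whether a torus with at least one corner has a tiling is decidable in polynomial time with an oracle for $L$.
\item A board in which $h$ or $k$ has a fixed point has no tiling.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an oblivious nondeterministic one-tape machine for $L$, with blank symbol $\blank$. It starts in state $q_0$ on cell $1$. On inputs of length $n$, every computation visits exactly the cells $1,\dots,s(n)$ and halts after exactly $t(n)\geq1$ steps, where $s$ and $t$ are polynomially bounded. It accepts by halting in state $q_{\rm acc}$. The standard simulation by clocked sweeps gives such a machine, and $s(n),t(n)$ can be computed by running any one branch.

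The vertical colors are a wall color, the tape symbols $a$, and the state-symbol pairs $(q,a)$. The horizontal colors are three \emph{floor colors} start, input and pad, an empty color, and $(q,\rightarrow),(q,\leftarrow)$ for all states $q$. Horizontal sides not mentioned below have the empty color.
\begin{itemize}
\item A wall tile has the wall color on its north and south sides.
\item A corner tile has the wall color on its north and south sides, start on its east side, and any floor color on its west side.
\item A floor tile with label $a\in\{0,1\}$ has start or input on the west and input on the east. A floor tile with label $a=\blank$ has any floor color on the west and pad on the east. In both cases the north color is $(q_0,a)$ if the west color is start, and $a$ otherwise. The south color is any tape symbol or any pair $(q_{\rm acc},b)$.
\item An interior tile may copy $a$ or $(q_{\rm acc},a)$ from south to north. For a transition that changes $(q,a)$ to $(q',b)$ and moves right, there is a tile with south $(q,a)$, north $b$ and east $(q',\rightarrow)$. For all $q'$ and $c$ there is a tile with west $(q',\rightarrow)$, south $c$ and north $(q',c)$. Left moves use the mirror images, with $(q',\leftarrow)$.
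\end{itemize}
Finally attach a bit to every color, and allow all choices in which opposite sides of a tile have different bits. These bits can be matched exactly when all cycles of $h$ and $k$ have even length. This gives property 3.

Consider a torus with a corner. For a tiling to exist, the cycle lengths must be even, the floors and corners must together form an $h$-invariant set, and the walls and corners must together form a $k$-invariant set. Check these conditions first. Pull the labeling back to $\mathbb Z^2$ by $(i,j)\mapsto h^ik^j(v_0)$, for any element $v_0$. Periodic floor rows and wall columns now divide the plane into rectangular rooms. On the torus there is one room for each corner. Every floor or interior element has a unique position in one room, found by walking west to a wall column and then south to a corner. The south colors of floor tiles are chosen independently of their other colors, so different rooms can be tiled independently.

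A room of width $0$ can always be tiled. Consider a room of width $W\geq1$ with $H$ interior rows. Its floor must read $w\blank^{W-|w|}$ for some $w\in\{0,1\}^*$. Successive rows then describe a computation on $w$. The head cannot cross a wall, and it must be in state $q_{\rm acc}$ at the next floor. So the room can be tiled exactly when $W\geq s(|w|)$, $H\geq t(|w|)$ and $w\in L$. This proves property 2. For property 1, take one sufficiently large room with $W$ and $H$ odd, on $\mathbb Z_{W+1}\times\mathbb Z_{H+1}$.
\end{proof}

\section{Sparse Perturbations of Parity}\label{relations}

\subsection{Signals}

There are four \emph{directions} $E,N,W,S$, and $\bar d$ denotes the direction opposite to $d$. Let $B$ be a large multiple of $4$, and put $m=\lceil6\log_2B\rceil$. A \emph{pattern} is an element of $\{0,1\}^B$. A pattern and its complement have the same parity.

There are three kinds of \emph{signals}, and every signal has a direction.
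\begin{itemize}
\item Each horizontal \emph{color} is a signal of direction $E$. Each vertical color is a signal of direction $N$.
\item There are four \emph{tokens} $t_1,t_2,t_3,t_4$, of directions $E,N,W,S$ respectively.
\item For each direction there are $m$ even \emph{probes} and $m$ odd probes.
\end{itemize}
A color is represented by a complementary pair $\{\alpha,\bar\alpha\}$ of even patterns. A probe is represented by a complementary pair of its own parity. A token is represented by two complementary pairs, one of each parity. Let $\Sigma_d$ be the set of patterns that represent signals of direction $d$, and let $\Sigma$ be the union of these four sets.

A \emph{signed permutation} is a map $\rho(\alpha)_i=\alpha_{\sigma(i)}+s_i$, where $\sigma$ permutes the coordinates and $s_i\in\{0,1\}$. It is \emph{trivial} if it is the identity or complementation.

\begin{lemma}\label{signals}
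For sufficiently large $B$ the patterns can be chosen so that:
\begin{enumerate}
\item Any two of the listed patterns, including complements, have Hamming distance at least $3$. In particular the sets $\Sigma_d$ are disjoint.
\item $|\Sigma|\cdot B/4<2^{B/4-1}$.
\item If a signed permutation $\rho$ maps all probe patterns of some direction $d$ and some parity $b$ into $\Sigma_{d'}$, then $d'=d$ and $\rho$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(\log B)$ complementary pairs, which gives property 2. Choose one representative of each, independently and uniformly with the required parity. Put
\[
D(\alpha,\beta)=|\operatorname{dist}(\alpha,\beta)-B/2|.
\]
This is unchanged when either argument is complemented. Given $\beta$, the distance from a random representative $\alpha$ takes each value with probability $O(B^{-1/2})$. Two different two-element sets of representatives have an element that lies in just one of them. By a union bound, with probability $1-O(B^{-1/2}\log^4B)$, property 1 holds and $D$ takes different values on different two-element sets.

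For a set $J$ of two or four coordinates, $\sum_{i\in J}\alpha_i$ is a uniform bit. It is constant over the $m$ probes of a given direction and parity with probability $2^{1-m}$. So with probability $1-O(B^{-2})$ this happens for no $J$, no direction and no parity. Fix a choice with all these properties.

Let $\rho$ be as in property 3. It maps distinct complementary pairs to distinct complementary pairs, and it preserves $D$. It therefore maps every set of two of the given probes to itself. Since $m\geq3$, it fixes every one of these probes. Thus $d'=d$, and $\rho(\alpha)\in\{\alpha,\bar\alpha\}$ for all their patterns. For $i\ne j$ we get
\[
\alpha_{\sigma(i)}+\alpha_{\sigma(j)}+\alpha_i+\alpha_j=s_i+s_j
\]
for all these patterns. This forces $\{\sigma(i),\sigma(j)\}=\{i,j\}$. Hence $\sigma$ is the identity, and then all $s_i$ are equal.
\end{proof}

\subsection{The relations}

Each relation has $4B$ variables, divided into four ordered \emph{ports} of size $B$, one for each direction. A port of direction $d$ \emph{sends} a signal of direction $d$ if its pattern represents that signal. It \emph{receives} a signal of direction $\bar d$ if its pattern represents that signal. It is \emph{silent} if its pattern is outside $\Sigma$. A vertex sends or receives a signal when one of its ports does.

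Put $\pi_\ell=1$ for the corner label, and $\pi_\ell=0$ for the other five labels.

\begin{definition}\label{def-rel}
The relation $R_\ell$ consists of all tuples that are in one of the following two modes.

\emph{Tile mode.} The ports $E,N$ send colors, the ports $W,S$ receive colors, and these four colors form a tile of $\mathcal T_\ell$.

\emph{Parity mode.} All of the following hold.
\begin{enumerate}
\item[(P1)] No color or probe is received.
\item[(P2)] For $j=1,2,3$, if $t_j$ is received then $t_{j+1}$ is sent. If $t_4$ is received then $t_1$ is not sent.
\item[(P3)] The tuple has parity $\pi_\ell$, or else a color, a probe or $t_1$ is sent.
\end{enumerate}
Let $\F_L$ be the set of the six relations $R_\ell$.
\end{definition}

Complementation preserves all signals and parities, so each $R_\ell$ has {\sc ars}. When all four ports are silent, $R_\ell$ just requires parity $\pi_\ell$. Suitable $B$ and patterns can be found by exhaustive search, so $\F_L$ is computable from the machine.

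\section{Interplay of Parity and Wiring}\label{wiring}

In a signed instance over $\F_L$, write $\pi_v$ for the bit belonging to the label of $v$. A connected instance is \emph{even} or \emph{odd} according to the value of $\sum_v\pi_v+\sum_e\epsilon_e$.

\subsection{Avoiding signals}

The next lemma allows any number of ports at a vertex, since we will also apply it after contracting parts of an instance.

\begin{lemma}\label{silence}
Let $H$ be a connected signed graph in which the half-edges at each vertex are divided into ports of size $B$. Prescribe the parity of every vertex and, optionally, the pattern of one port $p$. Suppose the set $X$ of assignments meeting these prescriptions is nonempty. Then some assignment in $X$ makes every port silent whose pattern is not constant on $X$. If no pattern is prescribed, some assignment in $X$ makes all ports silent.
\end{lemma}

\begin{proof}
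Regard the ports as the vertices of a $B$-regular graph, and take an Eulerian orientation of it. Each port is the tail of $B/2$ arcs and the head of $B/2$ arcs. The resulting orientation of $H$ is balanced and connected, hence strongly connected. Choose a spanning tree $T$ directed toward the vertex of $p$, or toward any vertex if there is no $p$. The root is the tail of no tree arc, and every other vertex is the tail of one.

Let $F$ be the set of edges with an end in $p$; it is empty if there is no $p$. Every arc of $T\cap F$ has its head in $p$. Extend $T\setminus F$ to a maximal spanning forest $T'$ of $H-F$, by adding at most $|T\cap F|$ edges. Call the edges outside $F\cup T'$ \emph{free}. By Lemma~\ref{parity}, their values parametrize $X$.

A port $q\ne p$ \emph{owns} the free arcs with tail in $q$. At least $B/2-1$ arcs with tail in $q$ lie outside $T$. Such an arc fails to be free only if it lies in $F\setminus T$, with its head in $p$, or in $T'\setminus T$. Summed over all $q\neq p$, the number of these failures is at most the number of arcs with head in $p$, which is $B/2$. Hence, with at most one exception $q^*$, every port $q\neq p$ owns at least $r=B/4-1$ arcs. If there is no $p$, there is no exception.

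For each nonexceptional port, select $r$ of the arcs it owns. By Lemma~\ref{signals}, $|\Sigma|(r+1)<2^r$. So we can set these arcs in such a way that, on the corresponding $r$ coordinates, the port differs in at least two places from every pattern in $\Sigma$. Set the other free edges arbitrarily. The nonexceptional ports are now silent, and they remain silent if any one free edge is changed.

Suppose $q^*$ is not silent and is not constant on $X$. Then changing some free edge changes its pattern. A fundamental cycle uses at most two half-edges at any vertex, so the pattern changes in one or two places. Since $\Sigma$ has minimum distance at least $3$, the port becomes silent.
\end{proof}

\begin{corollary}\label{even}
Every even connected instance is satisfiable. Every odd connected instance has an assignment that satisfies all but at most one vertex.
\end{corollary}

\begin{proof}
Prescribe the parities $\pi_v$, changing one of them in the odd case. Apply Lemmas~\ref{parity} and~\ref{silence}.
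\end{proof}

\subsection{Cuts of size two}

Let $\Omega$ be an odd connected instance with a cut $\{e,f\}$. Each side is connected, because every one of its components has a positive even number of outgoing edges. Delete $e$ and $f$, and on each side join the two exposed half-edges by a new edge. One sign for this edge gives an even instance, and the other gives an odd instance. Let $\Omega_1$ and $\Omega_2$ be the two odd instances obtained in this way.

\begin{lemma}\label{split}
$\Omega$ is satisfiable if and only if $\Omega_1$ or $\Omega_2$ is satisfiable.
\end{lemma}

\begin{proof}
A solution of $\Omega$ restricts to solutions of the two sides, closed up with signs $\epsilon_1,\epsilon_2$ such that $\epsilon_1+\epsilon_2=\epsilon_e+\epsilon_f$. Since $\Omega$ is odd, one of these two instances is odd.

Conversely, suppose $\Omega_1$ has a solution. Close the other side to an even instance, which has a solution by Corollary~\ref{even}. The two signs again satisfy $\epsilon_1+\epsilon_2=\epsilon_e+\epsilon_f$. By {\sc ars}, we may complement the second solution so that the two solutions respect the sign of $e$. They then respect the sign of $f$ as well.
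\end{proof}

\subsection{A criterion for satisfiability}

In this subsection $\Omega$ is odd and connected, and has no cut of size two. Every nonempty cut therefore has size at least four.

Two ports of opposite directions form a \emph{link} if, for every $i$, their $i$th half-edges are joined by an edge, and these $B$ edges all have the same sign. The two ends of a link always have the same parity. One end sends a signal exactly when the other receives it. A port that is in no link is \emph{loose}.

A \emph{cluster} is a connected component of the spanning subgraph formed by the links. Let $H$ be obtained by deleting the links and identifying each cluster to a single vertex. Its ports are the loose ports, and its cuts are cuts of $\Omega$. Write $K(p)$ for the cluster of a port $p$, and put $\pi_K=\sum_{v\in K}\pi_v$. An assignment of $H$ has \emph{defect at $K$} if $K$ has parity $\pi_K+1$ and every other cluster $K'$ has parity $\pi_{K'}$. The signs in a link sum to zero, so such assignments exist for every $K$.

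A pattern $\alpha$ is \emph{feasible} at a loose port $p$ if some assignment of $H$ with defect at $K(p)$ gives $p$ the pattern $\alpha$. This asks whether a linear system over $\mathbb Z_2$ is solvable.

The following lemma is the reason for having probes.

\begin{lemma}\label{unreceived}
Let $\alpha$ be feasible at a loose port $p$. Then $H$ has an assignment with defect at $K(p)$ in which no port other than $p$ receives a signal, and $p$ either has pattern $\alpha$ or sends a probe.
\end{lemma}

\begin{proof}
Let $F$ be the set of edges with an end in $p$. Call a port $q\ne p$ \emph{forced} if each of its edges belongs to $F$ or is a bridge of $H-F$. By Lemma~\ref{parity}, these are exactly the other ports whose patterns become constant when a feasible pattern is prescribed at $p$. If there is no forced port, Lemma~\ref{silence} finishes the proof.

Let $q$ be forced, and suppose that $B-r$ edges join $p$ to $q$. Call these the \emph{shared} edges. The other $r$ edges of $q$ are bridges of $H-F$. They separate pairwise disjoint sets $C_1,\dots,C_r$ from $K(q)$. The cut $\delta(C_i)$ of $H$ consists of one bridge and at least three edges of $F$. If $K(p)\notin C_i$, these edges are not shared, and their ends outside $p$ lie in $C_i$. At most one $C_i$ contains $K(p)$, and $p$ has only $r$ unshared half-edges. Hence $3(r-1)\leq r$, so $r\leq1$. Moreover, if $r=1$ then $K(p)\in C_1$. In particular, $q$ is the only forced port.

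\smallskip
\noindent{\bf Claim.} There are a parity $b$ and a signed permutation $\rho$ such that every pattern $\beta$ of parity $b$ is feasible at $p$ and forces the pattern $\rho(\beta)$ at $q$. Furthermore, either $\rho$ is nontrivial or the directions of $p$ and $q$ are not opposite.

\smallskip
Suppose $r=0$. The shared edges define a signed permutation $\rho$. They are parallel in $H$. So either $H-F$ is connected and all patterns are feasible, or $F$ is a cut and all patterns of one parity are feasible. The last assertion holds because $p$ and $q$ do not form a link.

Suppose $r=1$. Let $e$ be the unshared edge of $q$, and $f$ that of $p$. The cut $\delta(C_1)$ contains $e$ and the $B-1$ shared edges. It has even size, so it does not contain $f$. A nonempty cut contained in $F$ contains all or none of the shared edges, and so, having even size, it equals $F$. But if $F$ were a cut, then $\{e,f\}=F\mathbin\triangle\delta(C_1)$ would be a cut. Therefore $H-F$ is connected, and every pattern is feasible at $p$.

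The prescribed parities fix the sum of the bits across $\delta(C_1)$. Thus the unshared bit of $q$ equals the unshared bit of $p$, plus the parity of the pattern at $p$, plus a constant. For each parity $b$, the pattern at $q$ is therefore given by a signed permutation $\rho_b$. The maps $\rho_0$ and $\rho_1$ differ in exactly one sign, so at least one is nontrivial. This proves the Claim.

\smallskip
By the Claim and property 3 of Lemma~\ref{signals}, $p$ can send a probe with a feasible pattern $\beta$ such that $q$ receives no signal when its pattern is $\rho(\beta)$. Prescribe $\beta$ at $p$, and use Lemma~\ref{silence} to make all remaining ports silent.
\end{proof}

Tokens travel along the following walks. A \emph{route} of length $j\leq4$ is a sequence of ports $p_1,\dots,p_j$ such that $p_i$ has the direction of $t_i$, no two of these ports lie in the same link, and for $i<j$ the port $p_i$ is linked to a port at the vertex of $p_{i+1}$. We define three kinds of certificates.
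\begin{itemize}
\item A \emph{leak} is a loose port $p$ together with a feasible pattern by which $p$ sends a signal. If that signal is $t_j$, we also require $p$ to be the last port of a route of length $j$.
\item An \emph{open square} is a route of length $4$ in which $p_4$ is linked to a port at a vertex other than the vertex of $p_1$.
\item If there are no loose ports, following the links east and north defines permutations $h$ and $k$. We then regard $\Omega$ as a board, and a \emph{tiling} of this board is the third kind of certificate.
\end{itemize}

\begin{lemma}\label{criterion}
$\Omega$ is satisfiable if and only if it has a leak, or it has an open square, or it is a board that has a tiling.
\end{lemma}

\begin{proof}
\emph{Sufficiency.} A tiling gives a solution with every vertex in tile mode.

For the other certificates we first make an observation. Take an assignment of $H$ with defect at $K$, and any vertex $v_0\in K$. Apply Lemma~\ref{parity} inside each cluster, treating a link as one edge of sign $0$. This gives parities for the links under which every vertex $v\neq v_0$ has parity $\pi_v$. A link can be silent with either parity, and it can carry a token of a suitable direction with either parity. So we may specify the tokens on any chosen links and keep all other links silent.

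Given an open square, let $v_0$ be the vertex of $p_1$. By Lemma~\ref{silence}, take an assignment of $H$ with defect at $K(p_1)$ and all loose ports silent. Extend it so that $p_i$ sends $t_i$ for $i=1,\dots,4$, and the other links are silent. The vertex receiving $t_4$ is not $v_0$, and only $v_0$ sends $t_1$. So (P1)--(P3) hold everywhere.

Given a leak at $p$, take the assignment from Lemma~\ref{unreceived}. No loose port receives a signal in it, since $p$ itself is sending one. If $p$ sends a color or a probe, let $v_0$ be its vertex and keep all links silent. Otherwise $p$ sends $t_j$ and ends a route $p_1,\dots,p_j$. Let $v_0$ be the vertex of $p_1$, which lies in $K(p)$. Let $p_i$ send $t_i$ for $i<j$, and keep the other links silent. Again (P1)--(P3) hold everywhere.

\smallskip
\emph{Necessity.} Fix a solution. Call a cluster $K$ \emph{defective} if its parity in $H$ differs from $\pi_K$. Since $\Omega$ is odd, the number of defective clusters is odd. In a spanning tree of $H$, take the smallest subtree containing them. Let $K$ be a leaf of this subtree, or its only vertex. Then $K$ is defective. Pair up the other defective clusters and flip the tree path between each pair. These paths avoid $K$, and the result has defect at $K$. It follows that \emph{the pattern of every loose port of $K$ in our solution is feasible}.

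Return to the original solution. Some vertex $v\in K$ has parity different from $\pi_v$. In either mode, $v$ sends a color, a probe or $t_1$.

Suppose $v$ sends a probe. Neither mode allows a probe to be received. So the sending port is loose, and we have a leak.

Suppose $v$ sends $t_1$. A vertex that receives a token is in parity mode. By (P2), we can follow $t_1,t_2,\dots$ until a token is sent on a loose port or $t_4$ is received through a link. The links traversed are distinct, because they carry different tokens, and we remain inside $K$. In the first case we have a leak. In the second case the vertex receiving $t_4$ does not send $t_1$. It is therefore not $v$, and we have an open square.

Finally, suppose $v$ sends a color and there is no leak. Then every color sent by a vertex of $K$ is sent through a link. Its receiver is in tile mode by (P1). So the set $U$ of vertices of $K$ in tile mode is nonempty, and all its $E$ and $N$ ports are linked to $W$ and $S$ ports of $U$. By counting, these links use all the $W$ and $S$ ports of $U$. No edge leaves $U$, so $U$ is the whole instance. Thus $\Omega$ is a board, and the solution gives a tiling.
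\end{proof}

\subsection{Completing the reductions}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $w$, take the torus from property 1 of Lemma~\ref{tiling}. Place $R_\ell$ at each element of label $\ell$, and implement $h$ and $k$ by links. All signs may be $0$, or all may be $1$. There is one corner, so the instance is odd. It has no cut of size two and no loose port. It has no open square, because $h$ and $k$ commute. By Lemma~\ref{criterion}, it is satisfiable exactly when $w\in L$.

Conversely, take any signed instance and treat its components separately. Even components are satisfiable. Apply Lemma~\ref{split} repeatedly to each odd component. Each application partitions the vertices, so this takes polynomial time. It remains to decide satisfiability of odd connected instances without cuts of size two.

There are only linearly many choices of a port, a signal pattern and a route. We can therefore search for leaks by Gaussian elimination, and for open squares directly. If one is found, the instance is satisfiable. If none is found and there is a loose port, it is unsatisfiable.

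Otherwise we have a board with no open square, and must decide whether it has a tiling. If $h$ or $k$ has a fixed point, it has none. If neither has a fixed point, the walk east, north, west, south from any vertex uses four distinct links, so it is a route. As there is no open square, $k^{-1}h^{-1}kh$ is the identity. The board is connected, so it is a torus. It has a corner because the instance is odd. Now apply property 2 of Lemma~\ref{tiling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-main}]
Let $R$ be the Cartesian product of the six relations of $\F_L$. It has {\sc ars}. Splitting each vertex into six converts an instance over $R$ to an equivalent instance over $\F_L$.

For the converse, take a single vertex of any label. Join its $E$ port to its $N$ port and its $W$ port to its $S$ port, coordinate by coordinate, with the required sign. This instance is satisfiable: let $E$ send a probe, which $N$ does not receive, and keep $W$ and $S$ silent. By adding such components to an instance over $\F_L$, we can make the six labels occur equally often. Grouping the vertices into sextuples then gives an equivalent instance over $R$.
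\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-cor}]
Ladner's theorem~\cite{Ladner} gives a language in $\mathrm{NP}\setminus\mathrm P$ that is not NP-hard under Turing reductions. Apply Theorem~\ref{intro-main} to it.

For a Turing machine $M$, let $L_M$ consist of the satisfiable formulas $\psi$ such that $M$ halts on the empty input within $|\psi|$ steps. The corresponding relation is computable from $M$. If $M$ does not halt, $L_M$ is empty and the Holant problem is in P. If $M$ halts, $L_M$ differs from SAT on finitely many inputs, and the Holant problem is NP-complete.
\end{proof}

The construction also covers two common variants. The second contrasts with the dichotomy for Boolean maximum CSP without an occurrence bound~\cite{Creignou}.

\begin{corollary}
The following problems are polynomial-time Turing equivalent to $L$:
\begin{enumerate}
\item $\mathrm{CSP}(\F_L)$ with each variable occurring at most twice;
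\item computing the maximum number of simultaneously satisfiable constraints in such an instance.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose a component has variables that occur once. Take two copies of it, and identify each such variable with its copy. The result is connected and even, so the component is satisfiable. All other components are covered by Theorem~\ref{main}. By Corollary~\ref{even}, the minimum number of violated constraints is the number of unsatisfiable components.
\end{proof}

\section{A Dichotomy for Eulerian Orientations}\label{eo}

In this section $\F$ is a finite set of EO relations and all edges have sign $1$. We begin with the algorithms.

\begin{lemma}\label{eo-easy}
Under any of the three conditions of Theorem~\ref{main-eo}, $\Dec(\neq_2\mid\F)$ is in {\rm P}.
\end{lemma}

\begin{proof}
Condition 1 is immediate. Under condition 2, a solution is a common basis of two matroids on the half-edges. One is the direct sum of the vertex relations. The other is the partition matroid that selects one half of each edge.

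For condition 3 we use the linear programming method that Guan, Shao and Shi~\cite{GSS} introduced for $\oplus$. Seek a probability distribution $\lambda_v$ on the relation at each vertex $v$, such that the means of the two halves of every edge sum to $1$. Every solution gives a feasible point, so reject if there is none. Otherwise compute the set $S_v$ of tuples that have positive probability at some feasible point. By averaging, one feasible point has support $S_v$ at every $v$.

For this point, let $\lambda'_v$ be the distribution of $\varphi$ applied to three independent samples from $\lambda_v$. A coordinate with mean $x$ gets mean $g(x)$, where $g(1-x)=1-g(x)$ because $\varphi$ commutes with complementation. So the edge equations still hold, and the expected total weight is half the number of half-edges. If $\F$ is $\varphi$-up, every outcome at every vertex has at least half weight. Hence every outcome has exactly half weight, and so belongs to its relation. The $\varphi$-down case is symmetric.

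Thus $\lambda'$ is feasible, which shows that each $S_v$ is closed under $\varphi$. Replacing the vertex relations by the $S_v$ preserves all solutions. Only finitely many relations can occur as $S_v$, so Theorem~\ref{schaefer} applies.
\end{proof}

\begin{lemma}\label{eo-gadget}
If conditions 1 and 2 of Theorem~\ref{main-eo} fail, then $\neq_4$ is realizable from $\F$.
\end{lemma}

\begin{proof}
Take an unsatisfiable instance. Start with the product of its vertex relations, and merge its edges one at a time. Consider the last nonempty relation obtained. Two of its variables, say $x_1,x_2$, are equal in all its tuples. Choose one tuple. Since it is balanced, we can select two variables with value opposite to $x_1$, and divide the rest into pairs of opposite values. Merge those pairs. We obtain a nonempty EO relation of arity $4$ with $x_1=x_2$, that is, a nonempty subset of $\{0011,1100\}$.

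If it has both tuples, we are done. Otherwise one more merging realizes $\{01\}$, which allows us to fix equally many variables to $0$ and to $1$. Two tuples of an EO relation have equally many common $0$'s and common $1$'s. So we can fix all the coordinates on which they agree.

Let $R$ be a nonempty realizable relation that is not a matroid, of least arity $2n$. Let $A,A'\in R$ and $i\in A\setminus A'$ violate the exchange condition. By minimality $A'$ is the complement of $A$, and clearly $n\geq2$.

Suppose $n\geq3$. Choose $a\in A-i$ and $a'\in A'$, and merge these two variables. The result is a matroid containing $A-a$ and $A'-a'$. So it contains $A-a-i+j$ for some $j\in A'-a'$. Since $A-i+j\notin R$, we must have $A''=A-a-i+j+a'\in R$. Now $A,A''$ and $i$ also violate the exchange condition, and $A,A''$ differ in only four coordinates. Fixing the other coordinates contradicts minimality.

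Thus $n=2$. Take $A=\{1,2\}$ and $i=1$. Then $R$ contains $1100$ and $0011$, but neither $0110$ nor $0101$. So $x_2\leq x_1$ throughout $R$. Take a second copy with variables $y_1,\dots,y_4$. Merge $x_1$ with $y_1$, and $x_2$ with $y_2$. The inequality $y_2\leq y_1$ becomes $x_1\leq x_2$. Hence $x_1=x_2$, and the resulting relation on $x_3,x_4,y_3,y_4$ is $\neq_4$.
\end{proof}

The last lemma adapts to the decision setting the simulation of variables by disequalities in~\cite{CFS}, and the balancing of triples in~\cite{MWX}.

\begin{lemma}\label{eo-hard}
If $\neq_4$ is realizable from $\F$ and condition 3 of Theorem~\ref{main-eo} fails, then $\Dec(\neq_2\mid\F)$ is {\rm NP}-complete.
\end{lemma}

\begin{proof}
Fix $\varphi\in\{\maj,\oplus\}$. Define the \emph{excess} of a tuple to be its weight minus half its length. Since $\F$ is not $\varphi$-up, some relation has a triple whose image lies outside that relation and has excess at most $0$. Since $\F$ is not $\varphi$-down, there is also such a triple with excess at least $0$. Take a Cartesian product of suitable numbers of copies. We obtain a realizable relation $R$ and $\alpha,\beta,\gamma\in R$ such that $\varphi(\alpha,\beta,\gamma)\notin R$ has excess $0$.

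Encode a bit $x$ by $(-1)^x$. For $t\in\{\pm1\}^3$, let $n_t$ count the coordinates at which $(\alpha,\beta,\gamma)$ takes the value $t$. In this encoding
\[
\oplus(t)=t_1t_2t_3,\qquad \maj(t)=\tfrac12(t_1+t_2+t_3-t_1t_2t_3).
\]
The three tuples and their image are balanced. So $(n_t)$ is orthogonal to $t_1,t_2,t_3$ and $t_1t_2t_3$, which span the odd functions on $\{\pm1\}^3$. Hence $n_t=n_{-t}$ for all $t$.

For each pair $\{t,-t\}$ that occurs, introduce one Boolean variable. Substitute it for the coordinates of $R$ of type $t$, and substitute its negation for those of type $-t$. This defines a relation $Q_\varphi$. The tuples $\alpha,\beta,\gamma$ give three tuples of $Q_\varphi$ whose image under $\varphi$ is not in $Q_\varphi$. By Theorem~\ref{schaefer}, $\mathrm{CSP}(Q_{\maj},Q_\oplus,\neq_2)$ is NP-complete.

Given an instance of this CSP, eliminate the $\neq_2$ constraints by replacing variables with literals. If those constraints are inconsistent, output a fixed unsatisfiable instance, such as $\neq_4$ with each pair of equal variables merged. Otherwise expand each $Q_\varphi$ by its definition. Every variable now occurs equally often positively and negatively, because this is true within each constraint. A variable with $k\geq1$ occurrences of each sign can be replaced by a gadget for $\neq_{2k}$. This gives an equivalent instance of $\Dec(\neq_2\mid\F)$.
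\end{proof}

Lemmas~\ref{eo-easy}--\ref{eo-hard} prove Theorem~\ref{main-eo}, and with it Theorem~\ref{intro-eo}. The same conclusion holds for arbitrary prescribed out-degrees.

\begin{corollary}
If each relation of a finite set $\mathcal G$ has constant weight, then $\Dec(\neq_2\mid\mathcal G)$ is either in {\rm P} or {\rm NP}-complete.
\end{corollary}

\begin{proof}
Each relation has a fixed excess, and the total excess of a satisfiable instance is zero. By Dickson's lemma there are finitely many minimal nonempty multisets of relations with total excess zero. Their Cartesian products form a finite set $\F$ of EO relations. The vertices of an instance with total excess zero can be greedily partitioned into such multisets. So the problems for $\mathcal G$ and $\F$ are equivalent.
\end{proof}

\section{Conclusion and Outlook}

Boolean Holant problems have a dichotomy for computing the partition function. Deciding whether the partition function vanishes can have any complexity in NP, even for one $0$-$1$ signature with {\sc ars}. The main technique is a parity constraint with sparse exceptions. Parity carries one obstruction through an entire connected instance, and the exceptions remove it if a test finds a fault in the wiring. For Eulerian orientations no such construction is possible unless $\mathrm P=\mathrm{NP}$. There, a single unsatisfiable instance already yields $\neq_4$ or a pair of constants, and a dichotomy follows.

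We leave two questions open. First, conditions 2 and 3 of Theorem~\ref{main-eo} are finite tests, but we give no algorithm for condition 1. Can one decide whether every instance over a given set of EO relations is satisfiable? Second, our reductions preserve satisfiability and do not approximate the number of solutions of a badly wired instance. Is every problem in \#P equivalent, under approximation-preserving reductions, to a Boolean Holant problem with nonnegative weights?

\end{document}
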